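\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{The maximal dimension of planar elliptic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the dimension of elliptic measure in the plane depends on the ellipticity constant $K$. The theorems of Jones--Wolff and Astala lead to the bound $2K/(K+1)=1+k$, where $k=(K-1)/(K+1)$. Although both theorems are sharp, we show that this bound is not sharp for any $K>1$. In every bounded domain, the dimension is at most $1+k(k+\theta)/(1+\theta k)$, where $\theta<1$ is an absolute constant. The main ingredient is an $L^1$ estimate for the Hessian of Green's function which takes its positivity into account.

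In the other direction, we construct elliptic measures on quasidisks of dimension at least $1+0.879\,k$ for small $k$.
\end{abstract}

\maketitle

\section{Introduction}

Extending Makarov's upper bound for simply connected domains \cite{Mak}, Jones and Wolff \cite{JW} proved that harmonic measure in any planar domain has dimension at most one. Here, the dimension of a measure is the infimum of the Hausdorff dimensions of Borel sets of full measure.

The situation is different for equations $\dv A\nabla u=0$ with real measurable coefficients. We say that $A$ is \emph{$K$-elliptic} if, almost everywhere,
\begin{equation}\label{eq:ell}
|\xi|^2+|A\xi|^2\le (K+1/K)\,\langle A\xi,\xi\rangle,\qquad \xi\in\mathbb R^2 .
\end{equation}
The matrix need not be symmetric. When it is, \eqref{eq:ell} says that its eigenvalues lie in $[1/K,K]$. Throughout, $k=(K-1)/(K+1)$. The \emph{elliptic measure} $\omega_A^p$ of a bounded domain $\Omega$ represents the value at $p\in\Omega$ of the solution to the Dirichlet problem. By Harnack's inequality, its dimension does not depend on $p$. We are interested in the function
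\[
D(k)=\sup\{\dim\omega_A:\ \Omega\subset\C \text{ a bounded domain},\ A \text{ is $K$-elliptic}\}.
\]

Sweezy \cite{Sw} showed that $D(k)\to2$ as $k\to1$. Further examples, with scalar coefficients, were given by David and Mayboroda \cite{DM} and by Perstneva \cite{Per}. The best dimension bound for a given ellipticity is also the subject of \cite[Challenge 10]{ABG}.

As for upper estimates, Guill\'en-Mola \cite{Gui} related elliptic measure to harmonic measure by a quasiconformal change of variables. By Astala's theorem \cite{A}, a $k$-quasiconformal map takes a set of dimension one to a set of dimension at most $1+k$. Together with the Jones--Wolff theorem, this approach gives
\begin{equation}\label{eq:old}
D(k)\le 1+k=\frac{2K}{K+1}.
\end{equation}
Neither ingredient can be improved, so one may ask whether equality holds in \eqref{eq:old}. Our main result says that it never does.

\begin{theorem}\label{thm:upper}
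There is an absolute constant $0<\theta<1$ such that
\begin{equation}\label{eq:main}
D(k)\le d_\theta(k):=1+k\,\frac{k+\theta}{1+\theta k},\qquad 0<k<1.
\end{equation}
\end{theorem}

The gain over \eqref{eq:old} is $(1-\theta)k(1-k)/(1+\theta k)$. No connectivity, capacity density or Wiener regularity is assumed on the boundary.

By a theorem of Smirnov \cite{Sm}, a $k$-quasiconformal image of a line has dimension at most $1+k^2$. One might therefore suspect that $D(k)-1$ is also quadratic in $k$. In fact it is linear, with a slope not far from the one in \eqref{eq:old}:

\begin{theorem}\label{thm:lower}
For all sufficiently small $k>0$,
\[
D(k)\ge 1+0.879\,k .
\]
Moreover, $D(k)\ge (1-0.439\,k)^{-1}$ for every $0<k<1$. Both bounds hold already for quasidisks and symmetric matrices of determinant one.
\end{theorem}

In particular,
\[
0.879\le\liminf_{k\to0}\frac{D(k)-1}{k}\le\limsup_{k\to0}\frac{D(k)-1}{k}<1 .
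\]
We do not determine $D(k)$ exactly. The constant $\theta$ comes from a normal family argument, and we give no numerical value for it.

To prove Theorem \ref{thm:upper}, we follow \cite{A} and embed the change of variables in a holomorphic family. The first variation of the dimension in this family is controlled by the $L^1$ norm of the Hessian of Green's function $G$. Roughly speaking, we show that
\begin{equation}\label{eq:rough}
\frac2\pi\int_{\{\eps<G<1\}}|G_{zz}|\ \le\ \theta\log\frac1\eps+3\sum_{\nabla G(c)=0,\ G(c)>\eps}G(c)
\end{equation}
up to lower order terms; see Theorem \ref{thm:hessian} for the precise statement. The sum over critical points also measures how far the dimension of harmonic measure falls below one, and this compensates for its presence in \eqref{eq:rough}. The Schwarz--Pick lemma then turns the infinitesimal estimate into \eqref{eq:main}.

The proof of \eqref{eq:rough} uses touching paraboloids, as in the Alexandrov--Bakelman--Pucci estimate. Sharp integral inequalities for Hessians were obtained from counts of critical points by \v Sver\'ak \cite{Sv} and Guerra \cite{Gue}, and related counts are applied to conformal maps in \cite{BIPS}. Our inequality contains an additional term, which comes from the positivity of $G$. This term can only be small if the hyperbolic density is close to the modulus of a holomorphic function. The impossibility of such an approximation was exploited in \cite[Section 7]{AIPP} and by Hedenmalm \cite{Hed}. Using Hedenmalm's result, Ivrii \cite{Iv} showed that Smirnov's bound is not sharp for small $k$.

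For Theorem \ref{thm:lower}, we deform the unit circle independently from its two sides, as in \cite{PS}. The Beltrami coefficients are smoothed versions of those found by Astala, Ivrii, Per\"al\"a and Prause \cite[Section 5]{AIPP}, and the numerical constant is theirs.

\section{Elliptic measure and quasiconformal maps}

\subsection{Quasiconformal maps}
A map $h$ is \emph{$k$-quasiconformal} if it is a homeomorphic $W^{1,2}_{loc}$ solution of $\overline\partial h=\mu\,\partial h$ with $\|\mu\|_\infty\le k$. If $\mu$ has compact support, the \emph{principal} solution is normalised by $h(z)=z+\mathcal O(1/z)$. It satisfies
\begin{equation}\label{eq:neumann}
\partial h=1+\cS\mu+\cS(\mu\,\cS\mu)+\dots
\end{equation}
Here $\cC\mu=\frac1{\pi z}*\mu$ is the Cauchy transform and $\cS=\partial\cC$ is the Beurling transform, an isometry of $L^2$ with $\int f\,\cS g=\int g\,\cS f$. Integrals written without a measure are taken with respect to area.

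We use the following standard facts from \cite{AIM}, with constants depending only on $k$. Quasiconformal maps of $\C$ are power quasisymmetric and locally $1/K$-H\"older. Their Jacobians are Muckenhoupt weights, so that for some $0<\alpha\le1$ and every square $Q$,
\begin{equation}\label{eq:Ap}
\frac1{|Q|}\int_Q|\partial h|^{-\alpha}\le C\Big(\frac{\diam Q}{\diam h(Q)}\Big)^{\alpha}.
\end{equation}
On an open set where $\mu$ is smooth, $h$ is smooth and $\partial h\neq0$. If $\mu$ depends linearly on complex parameters, then the principal solution depends holomorphically on them, and so does $\partial h$ on such an open set.

\subsection{Change of variables}
The following reduction is essentially known, see \cite[Chapter 16]{AIM} and \cite{Gui}. We include a proof which covers all bounded domains.

\begin{lemma}\label{lem:reduction}
Suppose $\Omega$ is bounded and $A$ is $K$-elliptic. Then there is a $k$-quasiconformal map $h$ of $\C$ such that $\omega_A$ has the same null sets as $h_*\omega$, where $\omega$ is harmonic measure in $h^{-1}(\Omega)$. Conversely, each measure $h_*\omega$ of this form is the elliptic measure of a symmetric $K$-elliptic matrix of determinant one.
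\end{lemma}

\begin{proof}
Condition \eqref{eq:ell} is equivalent to $\|(I-A)(I+A)^{-1}\|\le k$, so it also holds for $A^T$. Fix a smooth probability density $\rho$ with compact support in $\Omega$, and let $g\in W^{1,2}_0(\Omega)$ solve $-\dv A^T\nabla g=\rho$. If $\phi$ is smooth and $u\in\phi+W^{1,2}_0(\Omega)$ solves $\dv A\nabla u=0$, then testing with $u-\phi$ gives
\begin{equation}\label{eq:sweep}
\int\rho(p)\Big(\int\phi\,d\omega^p_A\Big)=\int\rho u=\int\rho\phi-\int\langle A^T\nabla g,\nabla\phi\rangle .
\end{equation}
View $\xi=\nabla g$ and $\zeta=A^T\nabla g$ as complex numbers, and put
\[
Rw=\frac{\xi-\zeta}{\ \overline{\xi+\zeta}\ }\;\overline w,\qquad B=(I-R)(I+R)^{-1},
\]
with $R=0$ where $\xi=0$ and outside $\Omega$. The real-linear map $R$ is symmetric and traceless, and $\|R\|\le k$. Hence $B$ is symmetric and $K$-elliptic, $\det B=1$ and $B\xi=\zeta$. The same $g$ therefore solves $-\dv B\nabla g=\rho$. By \eqref{eq:sweep}, the $\rho$-averages of $\omega^p_A$ and $\omega^p_B$ coincide, and by Harnack's inequality $\omega_A$ and $\omega_B$ have the same null sets.

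By the measurable Riemann mapping theorem, the symmetric $K$-elliptic matrices of determinant one are exactly those of the form $B=J_f\,(Df^TDf)^{-1}$ with $f$ a $k$-quasiconformal map. Composition with $f$ takes $W_0^{1,2}(f(\Omega))$ onto $W^{1,2}_0(\Omega)$ and the Dirichlet integral to $\int\langle B\nabla u,\nabla u\rangle$. Thus $f_*\omega_B$ is harmonic measure in $f(\Omega)$, and both claims follow with $h=f^{-1}$.
\end{proof}

\section{The Hessian of Green's function}

\subsection{Green's function}\label{sec:setup}
Let $E$ be a compact set of positive capacity with connected complement, and let $\omega$ be harmonic measure in the complement with pole at infinity. Green's function
\begin{equation}\label{eq:green}
G(z)=\int\log|z-\zeta|\,d\omega(\zeta)-\log\cp E
\end{equation}
is non-negative and subharmonic in $\C$, and $\Delta G=2\pi\omega$. We refer to \cite{GM,Ran} for the potential theory used below.

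Fix $N\ge1$ and $c_0>0$. For small $\eps>0$, we call $E$ \emph{$\eps$-admissible} if $E\subset\overline\DD$, $\cp E\ge c_0$, and $E$ has finitely many components, each of diameter at least $\eps^N$. We write
\[
T=\log(1/\eps).
\]
In this section and the next, $E$ is $\eps$-admissible. Constants and error terms may depend on $N$ and $c_0$, but not on $E$.

Let $a=\log(3/\cp E)>1$. From \eqref{eq:green} we see that $G\le a$ for $|z|\le2$, and that $\{G\le a+2\}$ is contained in the disk $\mathcal D=\{|z|<24\}$. The critical points of $G$ lie in $\overline\DD$, and $|\nabla G|\asymp1$, $|D^2G|\le C$ for $3/2\le|z|\le24$. Also, $G\ge\log|z|$.

Beurling's projection estimate gives $G(z)\le C(\dist(z,E)/\eps^N)^{1/2}$. Hence $\dist(z,E)\ge c\,\eps^{N+2}$ wherever $G\ge\eps$. Since $|\nabla G|\le 2G/\dist(z,E)$, for small $\eps$ we get
\begin{equation}\label{eq:crude}
|\nabla G|\le\eps^{-N-2}\qquad\text{on }\{\eps<G<2\eps\}.
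\end{equation}

Fix a smooth probability density $\beta$ with compact support in $(1,2)$. Define $\Theta$ by
\[
\Theta''(s)=\eps^{-1}\beta(s/\eps)-\beta(s-a),\qquad\Theta(0)=\Theta'(0)=0 .
\]
For $2\eps\le s\le a$, we have $\Theta'(s)=1$ and $s-2\eps\le\Theta(s)\le s$. The function $U=\Theta(G)$ is smooth and non-negative in $\C$, and it is constant outside a compact subset of $\mathcal D$. Its Laplacian is
\begin{equation}\label{eq:nu}
\Delta U=2\pi(\nu-\nu_\infty),\qquad\nu=\frac1{2\pi\eps}\,\beta(G/\eps)\,|\nabla G|^2 .
\end{equation}
By the coarea formula, $\nu$ and $\nu_\infty$ are probability densities. The first is supported in $\{|z|<3/2\}$. The second is bounded and supported in $\{2<|z|<24\}$. Finally, set
\[
M=\frac2\pi\int|U_{zz}|,\qquad\Gamma=\sum_{\nabla G(c)=0}\Theta(G(c)),
\]
where the critical points in $\C\setminus E$ are counted with multiplicity. Only finitely many terms are non-zero.

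The following identity is the one underlying the Jones--Wolff theorem.

\begin{lemma}\label{lem:JW}
We have $\int\nu\log|\nabla G|=\Gamma+\mathcal O(1)$. In particular, $0\le\Gamma\le CT$.
\end{lemma}

\begin{proof}
In $\C\setminus E$ we have $\Delta\log|\nabla G|=2\pi\sum\delta_c$. Test this with $\zeta U$, where $\zeta$ is a cut-off function equal to $1$ for $|z|\le3/2$ and to $0$ for $|z|\ge2$. The annulus in between contributes $\mathcal O(1)$. The last claim follows from \eqref{eq:crude}.
\end{proof}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:hessian}
There is an absolute constant $1/2<\theta<1$ such that
\[
M\le\theta\,T+3\,\Gamma+o(T),\qquad\eps\to0 .
\]
\end{theorem}

\subsection{Touching paraboloids}
Let $e_1\ge e_2$ be the eigenvalues of $D^2U$, so that $e_1-e_2=4|U_{zz}|$. Put
\[
\tau=\max\Big\{1,\ e_1,\ \frac{|\nabla U|^2}{2U}\Big\},
\]
where the quotient is read as $0$ on $\{U=0\}$. The function $\tau$ is bounded, because
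\begin{equation}\label{eq:glaeser}
\Theta'(s)^2=2\int_0^s\Theta''\Theta'\le C\eps^{-1}\Theta(s).
\end{equation}

\begin{lemma}\label{lem:ABP}
We have
\begin{equation}\label{eq:ABP}
\int_{\mathcal D}\Big(\tau-\frac{e_1e_2}\tau\Big)\le|\mathcal D|+\int_{\mathcal D}\Delta U\,\log\tau .
\end{equation}
\end{lemma}

\begin{proof}
Fix $t\ge1$ and $y\in\mathcal D$. Let $z$ be a point where $U(z)-\frac t2|z-y|^2$ attains its maximum over $\C$. Then $y=z-\nabla U(z)/t$, which forces $z\in\mathcal D$, and $e_1(z)\le t$. Comparing with the value at $y$ and using $U\ge0$, we find
\[
U(z)-\frac{|\nabla U(z)|^2}{2t}\ge U(y)\ge0 .
\]
Thus $\tau(z)\le t$. In other words, the image of $\mathcal D\cap\{\tau\le t\}$ under $z\mapsto z-\nabla U/t$ covers $\mathcal D$. The Jacobian is non-negative on this set, so the area formula gives
\[
t^2|\mathcal D|\le\int_{\mathcal D\cap\{\tau\le t\}}\big(t^2-t\,\Delta U+e_1e_2\big).
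\]
Since $\nabla U$ has compact support, $\int\Delta U=\int e_1e_2=0$. Therefore
\[
\int_{\{\tau>t\}}\big(t^2-t\,\Delta U+e_1e_2\big)\le0 .
\]
Integrating against $dt/t^2$ over $(1,\infty)$, we obtain
\[
\int_{\mathcal D}\Big(\tau-1-\Delta U\log\tau+e_1e_2\,(1-1/\tau)\Big)\le0,
\]
which is \eqref{eq:ABP}.
\end{proof}

On the region $\{2\eps<G<1\}$, consider
\[
dm=\frac{|\nabla G|^2}{2\pi G}\,dxdy,\qquad u=\frac{G\,|G_{zz}|}{|G_z|^2},\qquad Y=\int(1-u)_+^2\,dm .
\]
The total mass of $m$ is $T-\log2$, and $\int u\,dm\le M$.

\begin{proposition}\label{prop:defect}
We have $M+Y/2\le T+2\Gamma+\mathcal O(\log T)$.
\end{proposition}

\begin{proof}
The integrand on the left of \eqref{eq:ABP} equals
\[
(e_1-e_2)+\frac{(\tau-e_1)^2}\tau+\frac{\tau-e_1}\tau\,\Delta U .
\]
The first term integrates to $2\pi M$. The third is non-negative, except on the support of $\nu_\infty$, where it is bounded. For the second, let $t_0=|\nabla G|^2/2G$. On $\{2\eps<G<1\}$ we have $\tau\ge t_0$ and $e_1=2|G_{zz}|=t_0u$. Since $(t-e_1)^2/t$ increases for $t\ge e_1$, the second term is at least $t_0(1-u)_+^2$ there, and its integral is at least $\pi Y$. As $\log\tau\ge0$, we conclude that
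\begin{equation}\label{eq:step}
M+Y/2\le\int\nu\log\tau+\mathcal O(1).
\end{equation}

Next, $\int|e_1|\le\pi M+C$. By the coarea formula and \eqref{eq:glaeser},
\[
\int\frac{|\nabla U|^2}{U}=2\pi\int_\eps^{a+2}\frac{\Theta'(s)^2}{\Theta(s)}\,ds\le CT .
\]
Thus $\int_{\mathcal D}\tau\le C(T+M)$, and Jensen's inequality gives
\[
\int\nu\log\frac{\eps\,\tau}{|\nabla G|^2}\le\log\int\frac{\eps\,\tau\,\nu}{|\nabla G|^2}\le\log(T+M)+C .
\]
Together with \eqref{eq:step} and Lemma \ref{lem:JW}, this yields
\[
M+Y/2\le T+2\Gamma+\log(T+M)+C .
\]
Since $\Gamma\le CT$, it follows first that $M=\mathcal O(T)$, and then that the error is $\mathcal O(\log T)$.
\end{proof}

\subsection{Green lines}
It remains to show that $Y$ and $\Gamma$ cannot both be small. We use the compactness argument of \cite[Section 7]{AIPP} in the following form.

\begin{lemma}\label{lem:box}
There is an absolute constant $0<\delta\le1$ such that for every square $Q=(x_0,x_0+s)\times(s,2s)$ and every holomorphic function $q$ on $Q$,
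\[
\int_Q\big|\,2y|q|-1\,\big|\,\frac{dxdy}y\ge\delta\int_Q\frac{dxdy}y .
\]
\end{lemma}

\begin{proof}
After translating and scaling, we may assume $Q=(0,1)\times(1,2)$. If the left side tends to zero along a sequence $q_n$, then this sequence is bounded in $L^1(Q)$ and hence normal. Any limit satisfies $|q|=1/(2y)$. This is impossible, as $\log y$ is not harmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hessian}]
Follow the gradient lines of $G$ from infinity down to the level $\eps$, stopping a line if it meets a critical point. There are finitely many critical points in $\{G>\eps\}$, and one of multiplicity $n$ stops at most $n+1\le2n$ lines. In this way, the inverse of the B\"ottcher coordinate at infinity continues to a conformal map $\psi$ with
\[
G(\psi(x+iy))=y .
\]
It is defined on the half-cylinder $(\mathbb R/2\pi\mathbb Z)\times(\eps,\infty)$ minus finitely many vertical slits $\{x_j\}\times(\eps,G(c_j)]$, one for each stopped line. Its image is $\{G>\eps\}$ minus finitely many arcs. In these coordinates,
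\[
dm=\frac{dxdy}{2\pi y},\qquad u=2y\,|\psi''/\psi'| .
\]

Consider the squares $(js,(j+1)s)\times(s,2s)$ in the cylinder, where $s=2\pi\cdot2^{-n}$ and $4\eps\le s\le1/2$. Each has mass $s\log2/2\pi$, and together they have mass $T-\mathcal O(1)$. A slit of height $H$ meets at most one square of each size $s<H$, so the squares which it meets have total mass at most $H/4$. If it meets any square, then $4\eps<H\le a$, and so $H\le2\Theta(H)$. Hence all the squares which meet slits have total mass at most $\Gamma$. Applying Lemma \ref{lem:box} to the remaining squares, we get
\[
\int|u-1|\,dm\ge\delta\,(T-\Gamma)-\mathcal O(1).
\]
On the other hand, by the Cauchy--Schwarz inequality and Proposition \ref{prop:defect},
\[
\int|u-1|\,dm=\int(u-1)\,dm+2\int(1-u)_+\,dm\le2\Gamma+2\sqrt{YT}+o(T).
\]
Therefore $2\sqrt{YT}\ge\delta T-3\Gamma-o(T)$.

Set $\theta=1-\delta^2/32$. If $\Gamma\le\delta T/6$, then $Y\ge\delta^2T/16-o(T)$, and the theorem follows from Proposition \ref{prop:defect}. If $\Gamma>\delta T/6$, then $T+2\Gamma\le\theta T+3\Gamma$, and it follows from the same proposition with $Y\ge0$.
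\end{proof}

\section{Holomorphic families}

We keep the notation of Section \ref{sec:setup}. Near a point where $G\approx\eps$, the natural length scale is $\eps/|\nabla G|$. The next proposition says that a quasiconformal map cannot make these scales too large on average.

\begin{proposition}\label{prop:motion}
Let $h$ be a principal $k$-quasiconformal map which is conformal outside $\overline\DD$. Then, uniformly over $\eps$-admissible sets,
\[
\int\nu\log\frac{|\nabla G|}{\eps\,|\partial h|}\ge\frac T{d_\theta(k)}-o(T),\qquad\eps\to0 .
\]
\end{proposition}

\begin{proof}
Write the dilatation of $h$ as $k\mu$ with $|\mu|\le1$. If we mollify $\mu$, the derivatives $\partial h$ converge in $L^2_{loc}$ by \eqref{eq:neumann}, and then $\log|\partial h|$ converges in $L^1_{loc}$ by \eqref{eq:Ap}. It therefore suffices to prove the estimate uniformly for smooth $\mu$ with $|\mu|\le1$ and support in $2\DD$.

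For $\lambda\in\DD$, let $h_\lambda$ be the principal solution with dilatation $\lambda\mu$. Choose the branch of $\log\partial h_\lambda$ which vanishes at $\lambda=0$, and consider the holomorphic function
\[
L(\lambda)=\int\nu\,\Big(\log\frac{|\nabla G|}\eps-\log\partial h_\lambda\Big).
\]
We need a lower bound for $\re L(k)$. By Lemma \ref{lem:JW},
\begin{equation}\label{eq:L0}
L(0)=T+\Gamma+\mathcal O(1).
\end{equation}
Since $\nu=\frac2\pi U_{z\overline z}+\nu_\infty$ and $\cS U_{z\overline z}=U_{zz}$, formula \eqref{eq:neumann} gives
\[
L'(0)=-\int\nu\,\cS\mu=-\frac2\pi\int\mu\,U_{zz}+\mathcal O(1).
\]
Thus, by Theorem \ref{thm:hessian},
\begin{equation}\label{eq:L1}
|L'(0)|\le\theta T+3\Gamma+o(T).
\end{equation}
Finally, Jensen's inequality and the area theorem $|h_\lambda(\mathcal D)|\le|\mathcal D|$ imply
\begin{equation}\label{eq:L2}
e^{-2\re L(\lambda)}\le\int\nu\,\frac{\eps^2|\partial h_\lambda|^2}{|\nabla G|^2}\le C\eps\int_{\mathcal D}|\partial h_\lambda|^2\le\frac{C\eps}{1-|\lambda|^2}.
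\end{equation}

Take any sequence of data with $\eps\to0$. By \eqref{eq:L0} and \eqref{eq:L2}, we may pass to a subsequence along which $\Gamma/T\to\gamma\ge0$ and $2L/T-1$ converges locally uniformly to a holomorphic function $\Phi$. It satisfies
\[
\re\Phi>0,\qquad\Phi(0)=p:=1+2\gamma,\qquad|\Phi'(0)|\le2(\theta+3\gamma).
\]
Write $\Phi=p\,(1+w)/(1-w)$, where $w\colon\DD\to\DD$ and $w(0)=0$. Then $b:=|w'(0)|\le(\theta+3\gamma)/p$. The Schwarz--Pick lemma for $w(\lambda)/\lambda$ gives $|w(k)|\le k(k+b)/(1+kb)$, and hence
\[
\re\Phi(k)\ge p\,\frac{1-|w(k)|}{1+|w(k)|}\ge\frac{p\,(1-k^2)}{(1-k)^2+2k(1+b)} .
\]
Now $p\ge1$, and since $\theta>1/2$,
\[
\frac{1+b}p\le\frac{1+\theta+5\gamma}{1+4\gamma}\le1+\theta .
\]
Consequently $\re\Phi(k)\ge(1-k^2)/(1+2\theta k+k^2)$. Along the subsequence,
\[
\lim\frac{\re L(k)}T=\frac{1+\re\Phi(k)}2\ge\frac{1+\theta k}{1+2\theta k+k^2}=\frac1{d_\theta(k)} .\qedhere
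\]
\end{proof}

\section{Upper bounds}

Proposition \ref{prop:motion} controls only an average. In a general domain, this average can be dominated by tiny boundary components which carry almost no harmonic measure. We deal with this by moving the pole and then discarding such components.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemma \ref{lem:reduction}, it suffices to consider $h_*\omega$, where $\omega$ is a harmonic measure and $h$ is $k$-quasiconformal. Suppose that $\dim h_*\omega>d\ge1$. We will show that $d\le d_\theta(k)$.

\medskip\noindent\emph{Step 1. Normalisation.}
The set of points $y$ at which $\limsup_{r\to0}r^{-d}\,h_*\omega(B(y,r))=\infty$ has dimension at most $d$. Hence there is a compact set $F$ of regular boundary points such that $\omega(F)>0$ and, for some $C_1$,
\begin{equation}\label{eq:frostman}
h_*\omega(B(y,r))\le C_1r^d,\qquad y\in h(F),\ r>0 .
\end{equation}
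Fix $0<\eta<1$. As a function of the pole, the harmonic measure of $F$ has supremum one. We choose the pole so that $\omega(F)>1-\eta$. By Harnack's inequality, this only changes the constant in \eqref{eq:frostman}.

After M\"obius transformations in the source and the target, the pole is $\infty=h(\infty)$, and the complement of the domain lies in $\frac14\DD$. We replace $h$ by the principal map which has the same dilatation in $\DD$ and is conformal outside $\overline\DD$. On $\DD$ the two maps differ by a conformal map, so \eqref{eq:frostman} persists. From now on, $C$ and $c$ depend only on $k$, while $C_1$, $C_2$ and the terms $\mathcal O(1)$, $o(T)$ may depend on all the data fixed so far.

Let $G_0$ be Green's function of the domain. It vanishes at each $x\in F$. For $r=|z-x|$, the Poisson and Jensen formulas give
\[
G_0(z)\le\frac3{2\pi}\int_0^{2\pi}G_0(x+2re^{it})\,dt=3\int_0^{2r}\omega(B(x,s))\,\frac{ds}s .
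\]
Since $\diam h(B(x,s))\le C(s/r)^{1/K}|h(z)-h(x)|$ for $s\le2r$, we deduce from \eqref{eq:frostman} that
\begin{equation}\label{eq:decay}
G_0(z)\le C_2\,\dist(h(z),h(F))^d .
\end{equation}

\medskip\noindent\emph{Step 2. An admissible set.}
For small $\eps$, define $\ell$ by $C_2(2\ell)^d=\eps/2$. Let
\[
F_j=\{z:\dist(h(z),h(F))\le j\ell\},\qquad j=1,2 .
\]
Exhaust the domain by smoothly bounded subdomains. Their harmonic measures converge weakly to $\omega$, and $F_1$ is a neighbourhood of $F$. We can therefore fix such a subdomain, with complement in $\frac12\DD$, whose harmonic measure $\sigma$ satisfies $\sigma(F_1)>1-\eta$. Its Green's function $g$ is at most $G_0$, so $g\le\eps/2$ on $F_2$ by \eqref{eq:decay}.

Choose a regular value $s\in(\eps/2,\eps)$ of $g$. The set $\{g\le s\}\subset\DD$ is a finite union of disjoint closed Jordan domains. Let $E$ be the union of those which meet $F_1$. Then $E\supset F$, and each component of $E$ contains the preimage under $h$ of a disk of radius $\ell$. Its diameter is thus at least $c\,\ell^K$. For small $\eps$, the set $E$ is $\eps$-admissible with $N=K+1$ and $c_0=\cp F$. Let $G$ and $\nu$ be associated to $E$ as in Section \ref{sec:setup}.

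The discarded components have total $\sigma$-measure less than $\eta$. Hence
\[
G=(g-s)_++W,
\]
where $W\ge0$ is the Green potential, in the complement of $E$, of a measure of mass less than $\eta$. We recall that a Green potential $P$ with $-\Delta P=2\pi\sigma'$ satisfies
\begin{equation}\label{eq:energy}
\int_{\{P<t\}}|\nabla P|^2=2\pi\int\min(P,t)\,d\sigma'\le2\pi t\,\|\sigma'\| .
\end{equation}
On the band $\mathcal B=\{\eps<G<2\eps\}$ we have $W<2\eps$ and $g<3\eps$. With $X=\{\eps/2<g<3\eps\}$, it follows that
\begin{equation}\label{eq:split}
|\nabla G|\le|\nabla W|+|\nabla g|\,\mathbf 1_X\ \text{ a.e.~on }\mathcal B,\qquad\int_{\mathcal B}|\nabla W|^2\le4\pi\eta\eps .
\end{equation}

\medskip\noindent\emph{Step 3. Local estimates for the gradient.}
Decompose $\C\setminus F_1$ into Whitney squares $Q$ with $10\diam Q\le\dist(Q,F_1)\le C\diam Q$, and keep those which meet $X$. As $X$ is disjoint from $F_2$, each of them contains a point $z$ with $\dist(h(z),h(F_1))\ge\ell$. By quasisymmetry,
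\begin{equation}\label{eq:size}
\diam h(Q)\ge c\,\ell .
\end{equation}
Let $B$ be the disk circumscribed about $Q$, let $r_Q$ be its radius, and let $m_Q=\sigma(4B)$. The disks $4B$ avoid $F_1$ and have bounded overlap, so $\sum m_Q\le C\eta$.

In $4B$, write $g=H_Q-P_Q$, where $H_Q$ is harmonic and $P_Q$ is the Green potential of $\sigma|_{4B}$. Then $0\le P_Q\le H_Q$ and $\int_{4B}P_Q\le Cr_Q^2m_Q$. We distinguish two types of squares.

Say that $Q$ is of type I if $H_Q\ge4\eps$ on $2B$. Then $P_Q>\eps$ on $2B\cap\{g<3\eps\}$, so this set has area at most $Cr_Q^2m_Q/\eps$. Let $\zeta$ be a cut-off function between $B$ and $2B$. Testing $\Delta g=2\pi\sigma$ with $\zeta^2(3\eps-g)_+$ gives
\[
\int_{Q\cap X}|\nabla g|^2\le C\eps\,m_Q+C\eps^2\int_{\{g<3\eps\}}|\nabla\zeta|^2\le C\eps\,m_Q .
\]

Otherwise $Q$ is of type II. By Harnack's inequality, $H_Q$, $P_Q$ and $g$ are then less than $C\eps$ on $2B$. From \eqref{eq:energy}, $\int_{2B}|\nabla P_Q|^2\le C\eps\,m_Q$. The number $a_Q=r_Q\sup_B|\nabla H_Q|$ satisfies $a_Q\le C\eps$, as well as
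\[
a_Q^2\le C\int_{2B}|\nabla H_Q|^2\le C\int_{2B}|\nabla g|^2+C\eps\,m_Q .
\]
Since $\int_{\{g<t\}}|\nabla g|^2=2\pi t$, summation over the squares of type II yields
\begin{equation}\label{eq:sum}
\sum_{\rm II}a_Q^2\le C\eps .
\end{equation}

Now put
\[
V=|\nabla W|+\sum_{\rm I}|\nabla g|\,\mathbf 1_{Q\cap X}+\sum_{\rm II}|\nabla P_Q|\,\mathbf 1_Q .
\]
By \eqref{eq:split} and the above estimates, $\int_{\mathcal B}V^2\le C\eta\eps$ and
\[
|\nabla G|\le V+\sum_{\rm II}\frac{a_Q}{r_Q}\,\mathbf 1_Q\qquad\text{a.e.~on }\mathcal B .
\]
Let $\mathcal B_0=\mathcal B\cap\{|\nabla G|\le2V\}$ and $\mathcal B_1=\mathcal B\setminus\mathcal B_0$. Since $\nu\le C|\nabla G|^2/\eps$,
\begin{equation}\label{eq:bad}
\int_{\mathcal B_0}\nu\le C\eta .
\end{equation}
Almost every point of $\mathcal B_1$ lies in a square $Q$ of type II and satisfies $|\nabla G|\le2a_Q/r_Q$.

\medskip\noindent\emph{Step 4. Conclusion.}
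Let $Z=\ell\,|\nabla G|/(\eps\,|\partial h|)$, and let $\alpha$ be as in \eqref{eq:Ap}. On $\mathcal B_1\cap Q$ we have
\[
Z\le\frac{C\ell}{r_Q\,|\partial h|},\qquad\nu\le\frac{Ca_Q^2}{\eps\,r_Q^2}.
\]
Hence \eqref{eq:Ap}, \eqref{eq:size} and \eqref{eq:sum} give
\[
\alpha\int_{\mathcal B_1}\nu\log Z\le\int_{\mathcal B_1}\nu Z^\alpha\le\frac C\eps\sum_{\rm II}a_Q^2\le C .
\]
On the other hand, \eqref{eq:crude} and \eqref{eq:Ap} show that $\int\nu Z^\alpha\le\eps^{-N_1}$ for small $\eps$, where $N_1=3N+9$ depends only on $k$. Using $\alpha\log Z\le N_1T+\eps^{N_1}Z^\alpha$ and \eqref{eq:bad}, we obtain
\[
\alpha\int_{\mathcal B_0}\nu\log Z\le C\eta T+1 .
\]
Since $\log(1/\ell)=T/d+\mathcal O(1)$, Proposition \ref{prop:motion} now gives
\[
\frac T{d_\theta(k)}-o(T)\le\log\frac1\ell+\int\nu\log Z\le\frac Td+C\eta T+\mathcal O(1).
\]
Letting $\eps\to0$, we find $1/d_\theta(k)\le1/d+C\eta$. As $C$ depends only on $k$ and $\eta$ was arbitrary, $d\le d_\theta(k)$.
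\end{proof}

\section{Lower bounds}

\subsection{A two-parameter family}
Let $s_0=20^{-20/19}$. The interval $(s_0,s_0^{1/20})$ has length $\kappa_0=\frac{19}{20}\,20^{-1/19}$, and $4\kappa_0^2/\log20=0.8791\ldots$ Choose a smooth function $0\le\chi\le1$ with compact support in this interval, such that $\kappa=\int\chi(s)\,ds$ satisfies
\[
\Lambda:=\frac{4\kappa^2}{\log20}>0.879 .
\]
With $n_j=20^j$, define
\[
\mu=\sum_{j\ge1}\chi(|z|^{n_j})\Big(\frac{\overline z}{|z|}\Big)^{n_j-2},\qquad
\mu^*=\sum_{j\ge1}\chi(|z|^{-n_j})\Big(\frac{z}{|z|}\Big)^{n_j+2}.
\]
The terms are supported on disjoint annuli, inside the unit circle for $\mu$ and outside it for $\mu^*$. Both coefficients are bounded by one and smooth off the circle. The pullback under $z\mapsto z^{20}$ takes each term to the next one, so $\mu$ and $\mu^*$ are invariant in a neighbourhood of the circle.

For $(t,\lambda)\in\DD^2$, let $f=f_{t,\lambda}$ be the principal solution with dilatation $t\mu+\lambda\mu^*$. Let $m_0$ be normalised arc length on the unit circle. The map $f_{t,0}$ is conformal outside $\overline\DD$, so $(f_{t,0})_*m_0$ is harmonic measure in a quasidisk containing $\infty$. Moreover, $f_{t,\lambda}\circ f_{t,0}^{-1}$ is $|\lambda|$-quasiconformal, no matter how close $|t|$ is to one. After M\"obius transformations which make the domains bounded, Lemma \ref{lem:reduction} shows that
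\begin{equation}\label{eq:test}
\dim\,(f_{t,\lambda})_*m_0\le D(k),\qquad t\in\DD,\ |\lambda|\le k .
\end{equation}
The same holds if $D(k)$ is defined using only quasidisks and symmetric matrices of determinant one.

\subsection{Lyapunov exponents}

\begin{lemma}\label{lem:lyap}
There is a holomorphic function $\mathcal L$ on $\DD^2$ such that
\[
\dim\,(f_{t,\lambda})_*m_0=\frac1{\re\mathcal L(t,\lambda)},\qquad\mathcal L(t,0)=1,\qquad\partial_t\partial_\lambda\mathcal L(0,0)=\Lambda .
\]
\end{lemma}

\begin{proof}
By invariance of the dilatation, the relation $R(f(z))=f(z^{20})$ defines a holomorphic and locally injective map $R$ near the image of the circle. For $z$ in a fixed annulus about the circle, put
\[
\varphi(z)=\log\frac{R'(f(z))}{20z^{19}},
\]
with the branch which vanishes at $t=\lambda=0$. This function is jointly continuous in $(z,t,\lambda)$. Off the circle, the chain rule gives
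\begin{equation}\label{eq:cob}
\varphi(z)=\log\partial f(z^{20})-\log\partial f(z).
\end{equation}
Hence $\varphi(z)$ is holomorphic in $(t,\lambda)$, first off the circle and then, by continuity, on it. Define
\[
\mathcal L=1+\frac1{\log20}\int\varphi\,dm_0 .
\]
By Koebe's theorem and quasisymmetry, for $|z|=1$ and a small fixed $r_0$,
\[
\diam f\big(B(z,r_0\,20^{-n})\big)\asymp|(R^{\circ n})'(f(z))|^{-1}.
\]
By the ergodic theorem, the right side is $20^{-n(\re\mathcal L+o(1))}$ for $m_0$-almost every $z$. These quasidisks have bounded eccentricity, and their $f_*m_0$-measure is comparable to $20^{-n}$. So the local dimension of $f_*m_0$ is $1/\re\mathcal L$ almost everywhere, which proves the first claim.

For the other two, choose smooth radial probability densities $\rho_j$ such that $\rho_j$ is supported between the supports of the $j$-th and $(j+1)$-th terms of $\mu^*$, and $z\mapsto z^{20}$ pushes $\rho_{j+1}$ forward to $\rho_j$. Let $I_j=\int\rho_j\log\partial f$. By \eqref{eq:cob},
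\begin{equation}\label{eq:tele}
(\mathcal L-1)\log20=\lim_{j\to\infty}\int\rho_{j+1}\,\varphi=\lim_{j\to\infty}(I_j-I_{j+1}),
\end{equation}
locally uniformly in $\DD^2$. When $\lambda=0$, the function $\log f'$ is holomorphic for $|z|>1$ and vanishes at infinity. Then $I_j=0$, and so $\mathcal L(t,0)=1$.

Let $b=\cS\mu$. By \eqref{eq:neumann}, the coefficient of $t\lambda$ in $\log\partial f$ is
\[
\cS(\mu\,\cS\mu^*)+\cS(\mu^*b)-b\,\cS\mu^* .
\]
The function $\cC\rho_j$ vanishes inside the annulus carrying $\rho_j$ and equals $1/(\pi z)$ outside it. In particular, $\cS\rho_j=0$ on $\DD$, so the first term does not contribute to $I_j$. Since $b$ is holomorphic for $|z|>1$ and vanishes at infinity, $\cC(b\rho_j)=b\,\cC\rho_j$. The coefficient of $t\lambda$ in $I_j$ is therefore
\[
\int\mu^*\big(b\,\cS\rho_j-\cS(b\rho_j)\big)=-\int\mu^*\,b'\,\cC\rho_j .
\]
Expanding the Cauchy kernel in a power series, we find for $|z|>1$ that
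\[
\cC\mu(z)=\sum_{i\ge1}\frac{2\kappa}{n_i}\,z^{1-n_i},\qquad b'(z)=\sum_{i\ge1}2\kappa(n_i-1)\,z^{-n_i-1}.
\]
By orthogonality on circles,
\[
\int\mu^*\,b'\,\cC\rho_j=\sum_{i\le j}4\kappa(n_i-1)\int_1^\infty\chi(r^{-n_i})\,r^{-n_i-1}\,dr=4\kappa^2\sum_{i\le j}\Big(1-\frac1{n_i}\Big).
\]
Substituting into \eqref{eq:tele} gives $\partial_t\partial_\lambda\mathcal L(0,0)=4\kappa^2/\log20=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The holomorphic function $t\mapsto\partial_\lambda\mathcal L(t,0)$ has derivative $\Lambda>0.879$ at the origin. By Cauchy's estimate, its modulus at some $t\in\DD$ is a number $\Lambda'>0.879$. Fix this $t$. For a suitable $\lambda$ with $|\lambda|=k$, we have
\[
\re\mathcal L(t,\lambda)=1-\Lambda'k+\mathcal O(k^2).
\]
The first assertion now follows from \eqref{eq:test} and Lemma \ref{lem:lyap}.

For the second, note that $\re\mathcal L-1/D(k)$ is non-negative on the torus $|t|=r$, $|\lambda|=k$, for any $r<1$. Its mean is $1-1/D(k)$, and its Fourier coefficient of index $(1,1)$ is $\Lambda rk/2$. Letting $r\to1$, we get $\Lambda k/2\le1-1/D(k)$, which gives $D(k)\ge(1-0.439\,k)^{-1}$.
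\end{proof}

\end{document}
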